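\documentclass[11pt, oneside, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
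\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dm}{\diamond}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Amod}{\mathcal{A}_s\text{-mod}}
\DeclareMathOperator{\coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{Spec}

\title{Multiplicative Geometric Langlands Duality on the Projective Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elliott and Pestun predicted a multiplicative version of the categorical geometric Langlands correspondence, in which flat connections are replaced by difference connections. We formulate and prove it in the rational case, for groups of type $A$, $D$, $E_6$ and $E_7$ with very general minuscule singularities, excluding finitely many small singularity types for each group. The derived category of the moduli stack of difference connections on $\PP^1$ is equivalent to the derived category of modules over a quantization of the multiplicative Hitchin system. The equivalence deforms Fourier--Mukai duality along the Hitchin fibers and sends the brane of difference opers to the canonical coisotropic brane. It also classifies the simple modules with nilpotent support, by a difference connection together with a character of its automorphism group.
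\end{abstract}

\maketitle

\section{Introduction}

The geometric Langlands correspondence can be viewed as a deformation of the duality between Hitchin systems. On one side Higgs bundles deform to flat connections, and on the other side functions deform to differential operators. Elliott and Pestun \cite{EP} studied the analogue of the Hitchin system with a group-valued Higgs field. They argued from five-dimensional gauge theory that, for a self-dual group, it should have a Langlands duality of its own, of the form
\begin{equation} \label{pseudo}
\text{A-Branes}(\mr{mHiggs}_G) \cong \coh(q\text{-Conn}_G).
\end{equation}
They called this a pseudo-conjecture \cite[Section 3.3]{EP}, since its mathematical formulation was left open. In this paper we'll formulate it and prove it in their main example, the rational one, for very general minuscule singularities. We start by describing the two sides.

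\subsection{Difference Connections}
Let $G$ be a simple, simply connected, simply laced complex group of rank $r$, with maximal torus $T$. We identify $\mf t$ with $\mf t^*$ using the invariant form $\kappa$ for which the roots have square length $2$. Fix a regular element $\gamma \in T$ and minuscule fundamental weights $\mu_1, \ldots, \mu_n$ whose sum $\lambda = \sum_i v_i \alpha_i$ lies in the root lattice. Throughout we assume
\begin{equation} \label{ample}
n \ge 3 \qquad \text{and} \qquad v_i \ge 2 \text{ for all } i,
\end{equation}
which excludes finitely many $\lambda$ for each $G$. Set $d = \sum_i (v_i - 1)$.

An \emph{$\eps$-connection} on a $G_\ad$-bundle over $\PP^1$ is, locally, a difference equation $\psi(z + \eps) = g(z)\psi(z)$. We'll ask that $g$ have singularities of types $\mu_j$ at points $m_j \in \CC$, and that it have formal type $\gamma(1 + \theta/z + \cdots)$ at infinity. So the parameters are $\eps$ and a point $s = (m, \theta)$ of the vector space $S = \CC^n \times \mf t$. Write $M_s$ for the moduli stack of these connections on topologically trivial bundles, with $\eps = 1$.

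For very general $s$ (that is, outside countably many hypersurfaces) $M_s$ is a smooth Deligne--Mumford stack of dimension $2d$. Outside type $A$ it can have orbifold points, which are connections reducing to a subgroup of maximal rank. It contains an affine space $\Op_s$ of dimension $d$, the space of \emph{difference opers}.

\subsection{Quantization of the Multiplicative Hitchin System}
When $\eps = 0$ we obtain instead a family $\X \to S$ of moduli spaces of stable multiplicative Higgs bundles, with a Hitchin map $\pi \colon \X \to B$. These are the Seiberg--Witten integrable systems of the conformal ADE quiver gauge theories \cite{NP}. Scaling the coordinate $z$ defines a $\Gm$-action, for which the symplectic form has weight one. Write $X$ for the fiber of $\X$ over $0 \in S$, and $\N = \pi^{-1}(0) \subset X$ for the nilpotent cone.

Kapustin and Witten \cite{KW} interpret A-branes as modules over a quantization, the free module being the canonical coisotropic brane. We'll take this as our definition of the left-hand side of \eqref{pseudo}. Let $\A$ be a $\Gm$-equivariant deformation quantization of the family $\X \to S$, and denote its parameter by $\eps$ as well. Specializing along the arc $\eps \mapsto \eps s$ gives a quantization $\A_s$ of $X$. We set
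\[\Amod = \{\Gm\text{-equivariant coherent } \A_s\text{-modules}\}/\{\eps\text{-torsion modules}\}.\]
This is the usual $\CC$-linear category attached to a filtered quantization, as in \cite{BPW}; equivariance has the effect of setting $\eps = 1$. For a cotangent bundle the same recipe gives coherent twisted $D$-modules.

\subsection{Multiplicative Geometric Langlands Duality}
Our main result is the following.

\begin{theorem}[See Section \ref{conclusion_section}] \label{main_thm}
There are a $\Gm$-equivariant quantization $\A$ of $\X \to S$ and an integral kernel $K$, whose classical limit is the Poincar\'e sheaf of $\pi$ outside a subset of codimension two in $B$, with the following property. For very general $s$, the kernel $K$ induces an equivalence
\[\Phi \colon D^b\coh(M_s) \overset\sim\longrightarrow D^b(\Amod).\]
Moreover:
\begin{enumerate}
\item $\Phi(\OO_{\Op_s}) \cong \A_s$.
\item $\Phi$ restricts to an equivalence of abelian categories between finite length sheaves on $M_s$ and $\A_s$-modules supported on the nilpotent cone.
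\end{enumerate}
\end{theorem}

\begin{corollary}
For very general $s$, the simple $\A_s$-modules with nilpotent support are in bijection with pairs consisting of a difference connection $y \in M_s$ and a character of $\mr{Aut}(y)$. The algebra $\End(\A_s)$ of quantum Hamiltonians is $\OO(\Op_s)$. The module obtained from $\A_s$ by fixing their eigenvalues is simple, and corresponds to the oper defined by those eigenvalues.
\end{corollary}

\begin{remark}
The equivariant quantizations of $\X \to S$ form a torsor under $H^2(X;\CC)$ (Lemma \ref{quant_lemma}). The kernel singles out one of them, whose class we don't compute. On the locus where the bundle is trivial, $X$ is a Hamiltonian reduction of a resolved affine Grassmannian slice. Such slices are quantized by truncated Yangians \cite{KWWY}, but we won't use this description.
\end{remark}

\begin{remark}
Theorem \ref{main_thm} doesn't cover all of \eqref{pseudo}. We don't treat the trigonometric and elliptic cases, special values of $s$, or non-minuscule singularities; the last restriction rules out $E_8$. We also don't construct Hecke functors. The equivalence is normalized instead by its classical limit and by property (1).
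\end{remark}

\subsection{Earlier Work}
Hurtubise and Markman \cite{HM} described the generic multiplicative Hitchin fibers, and Gallego \cite{Gallego} proved their Langlands duality. This is the classical limit of \eqref{pseudo} over an open part of the base. The $q$-Langlands correspondences of \cite{AFO, FKSZ} concern conformal blocks and Bethe equations rather than categories. The closest categorical results that we know of are in dimension $2d = 2$: Arinkin's work on connections with four singular points \cite{Arinkin1}, and Rains's derived equivalences between noncommutative surfaces and moduli spaces of difference equations \cite{Rains}. In type $A$, \eqref{pseudo} is expected to match a tamely ramified case of the ordinary correspondence under the Nahm transform \cite[Section 8]{EP}. We don't know of such a translation for the exceptional groups.

Several ideas in the proof come from elsewhere. Formal deformations of Fourier--Mukai transforms were studied in \cite{Arinkin2, Toda, ABP}, and quantized kernels were recently applied to Lagrangian fibrations in \cite{MSY}. Extending a Poincar\'e sheaf across codimension two by direct image is Arinkin's method \cite{Arinkin3}. The splitting in Lemma \ref{split_lemma} is the quantum dimension argument of \cite{CR}. Section \ref{local_section} uses the theory of Calabi--Yau orders \cite{IR}, in the spirit of Auslander and Goldman's criterion for freeness. The work here lies in passing from formal $\eps$ to $\eps = 1$, and from the good part of the base to the whole moduli space, without knowing a Fourier--Mukai equivalence for the bad fibers.

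\subsection{Outline of the Paper}
Part \ref{partA} contains the classical geometry. In Section \ref{moduli_section} we put all the moduli spaces into one smooth family with a contracting $\Gm$-action, and show that a very general $M_s$ contains no complete curves. In Section \ref{fiber_section} we describe the Hitchin fibers outside codimension two, and those through general orbifold points.

Part \ref{partB} proves the duality. In Section \ref{kernel_section} we transport the deformation by $\eps$-connections through the Poincar\'e sheaf to obtain a quantization, and extend both the quantization and the kernel over the whole base. In Section \ref{equivalence_section} we prove that the kernel is invertible. The absence of complete curves reduces this to a problem about orders over a complete local ring.

\renewcommand{\thepart}{\Alph{part}}
\part{The Multiplicative Hitchin System} \label{partA}

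\section{Moduli Spaces of Difference Connections} \label{moduli_section}
Write $\mathsf Q \subset \mathsf P$ for the root and weight lattices, $\omega_i$ for the fundamental weights, $W$ for the Weyl group and $h^\vee$ for the Coxeter number. We list the $\mu_j$ in the order of the nodes of the Dynkin diagram. Let $\sigma(z) = z + \eps$. The coordinates $z, \eps, m, \theta$ all have weight one for $\Gm$.

\subsection{Framed Connections}
\begin{definition}
A \emph{framed $\eps$-connection} consists of $G_\ad$-bundles $P_0, \ldots, P_n$ on $\PP^1$ and isomorphisms $\varphi_j \colon P_{j-1} \to P_j$ away from $m_j$. Here $P_0$ is topologically trivial and framed at $\infty$, and $P_n = \sigma^* P_0$. We require that $\varphi_j = (z - m_j)^{-\mu_j}$ in suitable trivializations near $m_j$, and that $g = \varphi_n \cdots \varphi_1$ satisfy $g(\infty) = \gamma$. Write $\M^\fr$ for the moduli space, with $\eps$ and $m$ allowed to vary.
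\end{definition}

When the $m_j$ are distinct, the chain is determined by $(P_0, g)$. The torus $T_\ad$ acts by changing the framing. Let $\mc L_j = \det R\Gamma(\ad P_j)^{-1}$, and let $\Theta$ be the line bundle of the divisor where $P_0$ is non-trivial, so that $\mc L_0 = \Theta^{2h^\vee}$.

Since $\gamma$ is regular, the framing extends to a trivialization on the formal disk at $\infty$ in which $g = \gamma(1 + \theta/z + \cdots)$ is torus-valued. This trivialization is unique up to a torus-valued series with constant term $1$, so $\theta$ is well-defined. We can use it to modify all the bundles at $\infty$ by $z^\nu$, for $\nu \in \mathsf P$. We denote the results by $\nu \cdot P_j$. This shifts $\theta$ by $\pm\eps\nu$, and it defines an action of $\mathsf Q$ on $\M^\fr$.

Bundles with a formal trivialization at $\infty$ form the thick Grassmannian \cite{Kashiwara}. Each of its components is closed in the projective space of a completed level one representation. It is covered by the open sets where $\nu \cdot P$ is trivial. These are the non-vanishing loci of the extremal Pl\"ucker coordinates $\tau_\nu$, whose weights for $\Gm \times T$ are $(\frac12 |\nu|^2 + \text{const}, \nu)$.

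It follows that $\M^\fr$ is covered by the $\mathsf Q$-translates of the open set $U$ where $P_0$ is trivial. For fixed $(\eps, m)$, $U$ is open in the convolution variety, an $n$-fold iterated bundle of flag varieties of dimension $2d + 2r$. It is projective over the affine variety of matrices $g(z)$, and every positive combination of $\mc L_1, \ldots, \mc L_{n-1}$ is relatively ample. For each root $\alpha$, a point with $\eps = 0$, $m = 0$ and $g = \gamma x_\alpha(1/z)$ shows that $U$ meets its translate by $\pm\alpha$. So $\M^\fr$ and its fiber over $\eps = 0$ are irreducible and rational.

For $x \in \M^\fr$, let $\Pi_j(x) \subset \mf t_\RR$ be the convex hull of the $\nu$ for which $\nu \cdot P_j$ is trivial.

\begin{lemma} \label{limit_lemma}
For $\xi \in \mf t_\QQ$, the limit $x_\xi$ of $x$ under the rational cocharacter $(1,\xi)$ of $\Gm \times T$ exists. The bundle $\nu \cdot P_j$ is trivial at $x_\xi$ exactly when it is trivial at $x$ and $\nu$ minimizes $\frac12|\nu|^2 + \kappa(\xi,\nu)$ subject to this. If $\kappa(\xi, -)$ is bounded below on every $\Pi_j(x)$, then $x$ also has a limit under $(0,\xi)$.
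\end{lemma}

\begin{proof}
Choose a formal trivialization as above. Then $x$ consists of $(\eps, m)$, the torus-valued series $g$, and a tuple of points in the thick Grassmannian. The conditions relating them are closed, because minuscule orbits are closed. The series has a limit, and each Pl\"ucker vector converges to its part of lowest weight. For generic $\xi$ that part is extremal. So the $T$-weights of all the non-zero Pl\"ucker coordinates lie in $\Pi_j(x)$, which gives the last statement.
\end{proof}

\subsection{Deformations and the Symplectic Structure}
\begin{prop} \label{KS_prop}
The space $\M^\fr$ is smooth over the space of $(\eps, m)$. Where $T_\ad$ has finite stabilizers, the quotient stack is smooth of relative dimension $2d$ over the space of $(s,\eps)$. It carries a non-degenerate relative $2$-form $\omega$ of weight one, which is closed when $\eps = 0$. If $\partial$ is a constant vector field on the parameter space, then on each fiber its Kodaira--Spencer class satisfies
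\begin{equation} \label{KS_eq}
\pm\, \omega(\mr{KS}(\partial)) = \frac 1{2h^\vee}\sum_{j=1}^n (\partial m_j - \partial m_{j+1})\, c_1(\mc L_j) \pm c_1(\partial\theta) \ \in H^1(\Omega^1).
\end{equation}
Here $m_{n+1} = m_1 - \eps$, $\mc L_n = \mc L_0$, and $c_1 \colon \mf t \to H^1(\Omega^1)$ is the Chern class of the torsor of framings.
\end{prop}

\begin{proof}
Put $\mf g_j = \ad P_j$, $\mf f_j = \mf g_{j-1} \cap \mf g_j$ and $\mf f_j^+ = \mf g_{j-1} + \mf g_j$. The tangent complex is the cone $\mc T$ of
\[\bigoplus_{j=1}^n R\Gamma(\mf f_j) \to \bigoplus_{j=1}^n R\Gamma(\mf g_j), \qquad (f_j) \mapsto (f_j - f_{j+1}), \quad f_{n+1} = \sigma^* f_1,\]
with a boundary condition at $\infty$. For $\M^\fr$, all sections vanish at $\infty$. For the quotient at fixed $\theta$, the $f_j$ have a common value in $\mf t$, while in the target the sections vanish and the sum of their $z^{-1}$-coefficients is orthogonal to $\mf t$.

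The form $\kappa$ identifies $\mf f_j^+$ with $\mf f_j^\vee$, and $dz$ has a double pole at $\infty$. So, for either boundary condition, Serre duality and the sequences $0 \to \mf f_j \to \mf g_{j-1} \oplus \mf g_j \to \mf f_j^+ \to 0$ give a skew isomorphism $\mc T \cong \mc T^\vee$.

An infinitesimal automorphism is $\mf t$-valued in the formal trivialization. It is also constant there: if $\eps \ne 0$ it is $\sigma$-invariant, and if $\eps = 0$ its invariant polynomials are regular on $\PP^1$. Hence $H^{-1}(\mc T) = 0$ in the framed case, and in the quotient $H^{-1}(\mc T)$ is the Lie algebra of the stabilizer. By duality $H^1(\mc T)$ vanishes whenever $H^{-1}(\mc T)$ does. This proves smoothness and defines $\omega$. When $\eps = 0$, $P_0$ is trivial and the $m_j$ are distinct, $\omega$ is the reduction of the residue pairing of \cite[Section 4.4]{EP}, which is the Sklyanin symplectic form. So it is closed.

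Now suppose $\partial\theta = 0$. The vector field $\partial + (\partial m_j)\partial_z$ is tangent to $z = m_j$, so it deforms the modification $\varphi_j$. The two deformations of $P_j$ obtained from $\varphi_j$ and $\varphi_{j+1}$ differ by a translation of $\PP^1$. That is, they differ by $(\partial m_j - \partial m_{j+1})\mr{at}_z(P_j)$, where $\mr{at}_z$ is the $z$-component of the Atiyah class of the universal bundle. Thus $\mr{KS}(\partial)$ is the image of these classes under $\bigoplus R\Gamma(\mf g_j(-2\infty)) \to \mc T$.

The transpose of this map is the map $\mc T \to \bigoplus R\Gamma(\mf g_j)[1]$ recording the deformations of the $P_j$. It is given by the other component $\mr{at}'$ of the Atiyah class. By Grothendieck--Riemann--Roch, $\int_{\PP^1} \kappa(\mr{at}_z(P_j), \mr{at}'(P_j)) = \pm c_1(\mc L_j)/2h^\vee$, which gives the formula.

Finally, varying $\theta$ relaxes the condition on the $z^{-1}$-coefficients, and the connecting map $\mf t \to \mc T[1]$ is the Kodaira--Spencer map. Its transpose $\mc T \to \mf t[1]$ is given by the common value at $\infty$, so it is the Atiyah class of the torsor of framings.
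\end{proof}

In particular $\omega(\mr{KS}(\partial_\eps)) = \pm c_1(\Theta)$.

\subsection{The Hitchin Map and Opers}
Let $p_i(z) = \prod_{\mu_j = \omega_i}(z - m_j)$. When $\eps = 0$, the functions
\[b_i(z) = \prod_k p_k(z)^{\kappa(\omega_i, \omega_k)} \cdot \tr_{V_{\omega_i}} g(z)\]
are polynomials $\tr_{V_{\omega_i}}(\gamma) z^{v_i} + \cdots$. Here $g$ is lifted to $G$ near $\infty$ so that $g(\infty) = \gamma$. Their coefficients Poisson commute \cite[Section 4.2]{EP}. The \emph{Hitchin base} $B$ is the vector space with coordinates $m$ and the non-leading coefficients of the $b_i$. Given $m$, the coefficients of $z^{v_i - 1}$ are equivalent to $\theta$. So $B \to S$ is a linear surjection with $d$-dimensional fibers, and the fiber coordinates have weights at least $2$.

An \emph{oper} is a connection of the form
\[g(z) = \prod_{i=1}^r x_{\alpha_i}(t_i(z))\, n_i\, p_i(z)^{-\omega_i},\]
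where $n_i$ represents a simple reflection. The factorization defines the chain of bundles. This is Steinberg's section \cite{Steinberg} extended to the Vinberg monoid (see \cite[Section 2]{Chi}), and $(t_i) \mapsto (b_i)$ is a weighted homogeneous polynomial automorphism over $\CC[p_1, \ldots, p_r]$. We take those $t_i$ for which $b \in B$.

To extend the bundle over $\infty$, observe that scaling $t_i$ by $u^{v_i}$ and $p_i$ by $u^{\deg p_i}$ conjugates $g$ by $u^\nu$. Here $(1-c)\nu = \pm\lambda$ for a Coxeter element $c$, and $\nu \in \mathsf P$ because $(1-c)\mathsf P = \mathsf Q$. After the gauge transformation $z^{\nu}$, the matrix $g$ is regular at $\infty$, with a constant value conjugate to $\gamma$. A further modification at $\infty$ makes the bundle topologically trivial. The exponent $\theta$ depends on $\eps$ only through a constant multiple of $\eps$. Absorbing this by a linear change of coordinates, we obtain an equivariant map
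\[\Op = B \times \mathbb A^1 \to [\M^\fr/T_\ad]\]
over $S \times \mathbb A^1$. At $\eps = 0$ it is a section $e$ of the Hitchin map. We are still free to translate it by $\mathsf Q$.

\subsection{Stability Conditions}
The following is a version of the $\xi$-stability of Chaudouard and Laumon \cite{CL}. Choose positive rational numbers $a_0 = 1, a_1, \ldots, a_{n-1}$, and a point $\chi \in \mf t_\RR$ lying on no rational affine hyperplane.

\begin{definition}
A point $x \in \M^\fr$ is \emph{stable} if $\chi \in \Pi(x) = \sum_j a_j \Pi_j(x)$. Write $\M \to S \times \mathbb A^1$ for the quotient stack of the stable locus by $T_\ad$, and $\X$ for its fiber over $\eps = 0$. Write $X_s$ and $B_s$ for the fibers of $\X$ and $B$ over $s$.
\end{definition}

Stability is an open condition, and stable points have finite stabilizers.

\begin{prop} \label{stability_prop}
We can choose $a_j$, $\chi$ and the translate of $\Op$ so that the following hold.
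\begin{enumerate}
\item $\M$ is a separated Deligne--Mumford stack of finite type, and a combination of the $\mc L_j$ and a character of $T_\ad$ is ample on its coarse space.
\item Every $\Gm$-orbit in $\M$ has a limit at $0$, and $\N = \pi^{-1}(0)$ is proper.
\item Every oper is stable, and $\Theta$ is semiample.
\item For very general $s$, all points of $\M^\fr$ over $(s,1)$ and $(s,0)$ are stable.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\N^\fr \subset \M^\fr$ be the locus where $\eps = 0$ and $b = 0$. There $g$ is conjugate to $\gamma$ away from $z = 0$. So $\N^\fr$ is the space of chains $x_0, \ldots, x_n = \gamma x_0$ in the affine Grassmannian at $0$. As $\gamma$ is regular, it is a locally finite union of the $\mathsf Q$-translates of one projective $T$-variety \cite{KV}. On it, $\Pi(x)$ is the usual moment polytope. Only finitely many of the translates contain stable points, so $\N$ is proper by geometric invariant theory.

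By Lemma \ref{limit_lemma}, the polytopes $\Pi(x_\xi)$ are the cells of the regular subdivision of $\Pi(x)$ defined by a positive definite quadratic function. If $x$ is stable, one of them contains $\chi$. So $x$ has a limit in $\N$, which proves (2). Every invariant neighborhood of $\N$ is therefore all of $\M$, and $\M$ has finite type.

Finitely many simplices now witness the stability of all stable points, and they all contain a rational point near $\chi$. For the corresponding linearization, the stable locus is covered by the non-vanishing loci of invariant monomials in the $\tau_\nu$. These loci are affine, by our description of $U$. This proves (1).

Let $x_0$ be the oper over the origin. Since $e$ is a section, $\theta$ is submersive at $x_0$. So by the duality in Proposition \ref{KS_prop}, the stabilizer of $x_0$ is finite. Its chain is determined by $g$, which has type exactly $\lambda$. Hence $\Pi_0(x_0)$ has non-empty interior. Translate $\Op$ so that $0$ is a vertex of it, choose $\chi$ in the interior close to $0$, and choose $a_1, \ldots, a_{n-1}$ much smaller still. Then $x_0$ is stable, and so are all opers, by the $\Gm$-action.

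For stable $x \in \N^\fr$, the lattice polytope $\Pi_0(x)$ has bounded size and passes close to $0$, so it contains $0$. Hence an invariant section of a power of $\Theta$ is non-zero at $x$. Together with (2), this proves (3).

Suppose $x$ is unstable. The cells $\Pi(x_\xi)$ are rational polytopes of bounded size, so $\Pi(x) \ne \mf t_\RR$ has a rational supporting hyperplane. By Lemma \ref{limit_lemma}, some connection with the same parameters is then fixed by a one-parameter subgroup of $T$, and so reduces to a proper Levi subgroup. A non-zero character $\varpi$ of that subgroup produces a rank one connection. Expanding it at $\infty$ gives $\kappa(\varpi,\theta) \in \ZZ\eps + \sum_j \ZZ m_j$. This proves (4).
\end{proof}

We fix these choices. By (4), for very general $s$ the fiber of $\M$ over $(s,1)$ is the whole stack $M_s$. A non-trivial element of $T_\ad$ acts non-trivially on each of the $n$ flag varieties in the convolution variety. So by \eqref{ample} the orbifold locus has codimension at least $3$ in every fiber of $\M$.

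\subsection{Consequences of the Scaling Action}
The next lemma collects standard properties of contracting actions. Differential forms and tangent bundles on $\X$ and $B$ will always be taken relative to $S$.

\begin{lemma} \label{weight_lemma}
\leavevmode
\begin{enumerate}
\item Let $Y$ and $Y'$ be closed invariant substacks of $\M$, of $\M \times \M$, or of a vector space with positive weights. An equivariant map $Y \to Y'$ is proper if the preimage of the core of $Y'$ (the points with a limit at $\infty$) is proper.
\item The map $\pi \colon \X \to B$ is proper and flat, and $\Op \to \M$ is a closed embedding.
\item Completion along $\eps = 0$ is an equivalence on equivariant coherent sheaves on $\M$, compatible with equivariant cohomology. The same holds for the restriction of $\M$ to the line through $(s,1)$, and for the fiber square of that restriction.
\item On $\X$ and on $X$, the groups $H^q(\Omega^p)$ have no negative weights. If exactly one of $p, q$ is zero, they have only positive weights.
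\item The cohomology of $X_s$ is independent of $s$, and $H^1(X_s;\CC) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The quotient $((Y \times \mathbb A^1) \setminus (\text{core} \times 0))/\Gm$ is a compactification of $Y$ \cite[Section 11]{Simpson}. Under our hypothesis the map extends to these compactifications, and takes boundary to boundary.

(2) Both maps are proper by (1). The cone $\N$ is isotropic, since it is proper and $\omega$ has non-zero weight. So all fibers of $\pi$ have dimension $d$, and $\pi$ is flat. At a point where $\pi$ is smooth, the stabilizer acts trivially on a Lagrangian subspace of the cotangent space, and so is trivial. This applies along $e$, so $e$ is a closed embedding. The claim for $\Op$ follows by graded Nakayama.

For (3) and (4) we use the Bia{\l}ynicki-Birula stratification as in \cite{Teleman}. Let $F$ be a fixed component, with attracting and repelling normal bundles $N^+$ and $N^-$. The local cohomology of a vector bundle $V$ along the stratum of $F$ is filtered by
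\[H^\bullet\big(F; V \otimes \mr{Sym}(N^{+\vee}) \otimes \mr{Sym}(N^-) \otimes \det N^-\big)[-\mr{rk}\, N^-],\]
and both $N^{+\vee}$ and $N^-$ have positive weights. So the cohomology of a coherent sheaf has weights bounded below, and each weight space can be computed modulo a power of $\eps$. This gives full faithfulness in (3). The fiber at $\eps = 0$ is projective over an affine variety, so every formal sheaf has a presentation by algebraic line bundles. This gives essential surjectivity.

The weights of $\Omega^p|_F \otimes \det N^-$ are non-negative, which gives the first claim of (4). The weight zero parts of $H^q(\OO)$ and $H^0(\Omega^p)$ embed into the same groups for the component $F_{\min}$ with open stratum. These vanish for $p, q > 0$, because $F_{\min}$ is unirational.

(5) The first claim is \cite[Corollary 1.3.3]{HRV}, and $H^1(X;\CC) = H^1(F_{\min};\CC) = 0$.
\end{proof}

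\begin{corollary} \label{curve_cor}
For very general $s$, the stack $M_s$ contains no complete curves, and $\Theta$ is ample on the fibers of $X_s \to B_s$.
\end{corollary}

\begin{proof}
There are countably many families of complete curves. So a curve $C$ in a very general fiber of a family deforms in every direction $\partial$ of the base of that family. The pullback of $\mr{KS}(\partial)$ to $C$ then comes from $H^1(T_C)$, and the class \eqref{KS_eq} has degree zero on $C$.

For the family $\M$, this says that all the $\mc L_j$ and all characters have degree zero, contradicting Proposition \ref{stability_prop}(1). For the family $\X$, it says that the $\mc L_j \otimes \mc L_0^{-1}$ and the characters have degree zero. So $\Theta$ is numerically a positive multiple of an ample bundle.
\end{proof}

\section{The Hitchin Fibers} \label{fiber_section}

\subsection{The Discriminant}
Fix distinct points $m_j$, and view $b$ as the graph of $z \mapsto (b_i(z))$ in $\mathbb A^1 \times \mathbb A^r$. The eigenvalues of $g$ define a normal $W$-cover $\mathbb T$ of $\mathbb A^1 \times \mathbb A^r$. Away from the $m_j$ it is locally $T \to T/W$. Near $m_j$ it is the toric variety of the cone over the convex hull of $-W\mu_j$. The restriction to the graph of the equation of its branch divisor $\mf D$ is
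\[\Delta_b(z) = \prod_j (z - m_j)^{\kappa(2\rho,\mu_j)} \prod_\alpha \big(1 - \alpha(g(z))\big).\]
So $b$ defines a $W$-cover of $\PP^1$, the cameral cover, whose monodromy at a simple zero of $\Delta_b$ is a reflection.

\begin{lemma} \label{disc_lemma}
For general $b$, the zeros of $\Delta_b$ are simple and distinct from the $m_j$. Outside codimension two, every multiple zero is double, and there is at most one at which the two colliding reflections are equal.
\end{lemma}

\begin{proof}
Since $v_i \ge 2$, we can prescribe the $1$-jet of $b$ at any point, or its values at any two points. This gives the first claim.

The divisor $\mf D$ is smooth at the general points of its intersection with $z = m_j$. Indeed, these lie under either an open orbit of the fiber of $\mathbb T$, or the orbit of an edge of the polytope. Since $\mu_j$ is minuscule, in the second case $\mathbb T$ is locally $xy = z - m_j$, with a reflection exchanging $x$ and $y$. So a multiple zero at $m_j$ is a condition of codimension two.

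Away from the $m_j$, a general singular point of $\mf D$ is a transversal node or cusp, with stabilizer of type $A_1 \times A_1$ or $A_2$. Outside codimension two, the graph meets the singular locus only at such points, and in a direction outside the tangent cone. This produces a double zero with two distinct reflections.

It remains to consider tangencies to the smooth part of $\mf D$. Pairs $(b, z_0)$ with a tangency at $z_0$ form a smooth variety, whose dimension is one less than that of the space of all $b$. The projection $(b,z_0) \mapsto b$ is an immersion exactly at simple tangencies. By generic smoothness, only simple tangencies occur over a general point of a divisor. The conormal line to the divisor is then spanned by a linear functional of the value at $z_0$. Such functionals are independent for two distinct points, so there is just one tangency.
\end{proof}

\subsection{Fibers in Codimension One}
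\begin{prop} \label{principal_prop}
The general fiber of $\pi$ is an abelian variety, principally polarized by $\Theta$.
\end{prop}

\begin{proof}
The fiber is connected, because $\X$ is irreducible and $\pi$ has a section. By abelianization \cite{DG, HM} it is the neutral component of $H^1(\PP^1; J)$, where $J$ is the group scheme of centralizers in $G_\ad$. The fibers of $J$ are connected, since Levi subgroups of $G_\ad$ have connected center.

Let $C^\circ$ be the complement of the branch points, and view $\mathsf P$ and $\mathsf Q$ as local systems on it. The exponential sequence identifies the period lattice $L$ of the fiber with the image of $H^1_c(C^\circ;\mathsf P)$ in $H^1(C^\circ; \mf t_\RR)$. On the cameral cover, $\ad P_0$ is a fixed modification of the sum of a trivial bundle and the line bundles attached to the roots. Since $\sum_\alpha \alpha \otimes \alpha = 2h^\vee\kappa$, Grothendieck--Riemann--Roch identifies $c_1(\Theta)$ with the cup product form defined by $\kappa$. In particular this form is integral, so $L \subset L^\vee$.

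By Poincar\'e duality, $L^\vee$ comes from the classes in $H^1(C^\circ;\mathsf Q)$ whose restrictions to the circles around the punctures are torsion. The torsion in $\mathsf Q/(1 - s_\alpha)\mathsf Q$ is generated by $\alpha$, which dies in $\mathsf P/(1-s_\alpha)\mathsf P$. So these classes lie in $L$, and $L = L^\vee$.
\end{proof}

Recall Mumford's partial compactification of the universal principally polarized abelian variety (see \cite[Section 2]{BFILM}). Its singular fibers are integral. Each is a $\PP^1$-bundle over an abelian variety with two sections glued together, and the polarization has degree one on the $\PP^1$.

\begin{prop} \label{diamond_prop}
There is an invariant open set $B^\dm \subset B$, with complement of codimension at least two, over which $\pi$ is a pullback of Mumford's family with zero section $e$. It meets every $B_s$.
\end{prop}

\begin{proof}
The locus over which $\pi$ is smooth meets every $B_s$, by generic smoothness. So we only need to treat the generic point of a divisor $Y \subset B$ dominating $S$.

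The monodromy around $Y$ differs from the identity by a map factoring through the groups $H^1_c(D; j_*\mf t)$. Here $D$ runs over small disks in which two branch points collide, and $j$ is the inclusion of $C^\circ$. If the two reflections are $s_\alpha$ and $s_\beta$, an Euler characteristic count shows that this group has dimension $2 - \mr{rk}\langle\alpha,\beta\rangle$. By Lemma \ref{disc_lemma}, the monodromy is trivial or a symplectic transvection. So the reduction is semi-abelian of toric rank at most one, and we can pull back Mumford's family to the local ring of $Y$.

In toric rank one this pullback has local equation $xy = t^k$, where $t$ is a uniformizer. Its crepant resolution $\X'$ has a special fiber with $k$ ruled components. In toric rank zero, let $\X'$ be the pullback itself. The coarse space of $\X$ is terminal, since it is symplectic with orbifold locus of codimension greater than two. It and $\X'$ are minimal models of the same generic fiber, so they are isomorphic in codimension one.

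By Corollary \ref{curve_cor}, $\Theta$ is relatively ample on $\X$ here. Its transform therefore has positive degree on the ruling of each of the $k$ components. These degrees add up to one, so $k = 1$. Now $\Theta$ is relatively ample on both models, so they are isomorphic.
\end{proof}

A superscript $\dm$ will denote restriction to $B^\dm$. On Mumford's family the polarization identifies the semi-abelian scheme with $\mr{Pic}^0$. So taking Hamiltonian vector fields and contracting with $c_1(\Theta)$ gives an isomorphism
\begin{equation} \label{R1_eq}
\Omega^1_{B^\dm} \overset\sim\longrightarrow R^1\pi_*\OO_{\X^\dm},
\end{equation}
which lowers weights by one. By Hartogs' theorem, $H^0(B^\dm; R^1\pi_*\OO)$ has only positive weights. Likewise the line bundle $\pi_*\Theta$ on $B^\dm$ is trivial, with a homogeneous generator $\tau \in H^0(\X;\Theta)$. We'll suppress twists by characters of $\Gm$.

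The addition map $a$ extends to a small resolution of $\X^\dm \times_B \X^\dm$. The \emph{Poincar\'e sheaf} $\mc P$ is the pushforward of $a^*\Theta \otimes (\Theta^{-1} \boxtimes \Theta^{-1})$. We'll use the following result about Mumford's family, which is stable under base change.

\begin{theorem}[{\cite[Theorem 1.5]{BMP}, \cite[Section 3]{BFILM}}] \label{FM_thm}
The sheaf $\mc P$ is maximal Cohen--Macaulay of rank one, and it defines an autoequivalence of the derived category of $\X^\dm$.
\end{theorem}

In particular $\mc P$ is flat over both factors. It is trivial along $e$, and translating one factor by a section tensors it with a line bundle from the other. For either projection we have
\begin{equation} \label{theta_eq}
Rp_{i*}\big(\mc P \otimes (\Theta \boxtimes \Theta)\big) = \OO \cdot a^*\tau.
\end{equation}
Indeed, the higher direct images vanish by the Kawamata--Viehweg theorem on the small resolution, whose canonical bundle is trivial. So the direct image is a line bundle. It is generated by $a^*\tau$ where $\pi$ is smooth, and therefore everywhere.

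\subsection{Fibers Through Orbifold Points}
By a \emph{fixed locus} in $\M$ or $\X$ we'll mean the image of a connected component of the stable points fixed by a finite subgroup of $T_\ad$. There are finitely many of these.

\begin{prop} \label{reduced_prop}
Let $y$ be a general point of a fixed locus in $\X$. Then $\pi$ is smooth on a dense open subset of the fiber through $y$.
\end{prop}

\begin{proof}
Let $b = \pi(y)$. We first claim that the $m_j$ are distinct and that $\Delta_b(m_j) \ne 0$. Consider the corresponding component of the fixed points in $\M^\fr|_{\eps = 0}$. It contains a $T$-fixed point, by Lemma \ref{limit_lemma}. The $T$-fixed locus is smooth over the space of $m$, so the component contains $T$-fixed points for general $m$. At such a point $g = \gamma\prod_j (z - m_j)^{\nu_j}$, with $\nu_j \in -W\mu_j$. Up to a unit, $\Delta_b(m_j)$ is then the product, over roots $\alpha \perp \nu_j$, of
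\[1 - \alpha(\gamma)\prod_{i \ne j}(m_j - m_i)^{\kappa(\alpha,\nu_i)}.\]
This is non-zero for general $m$, because $\alpha(\gamma) \ne 1$. The claim follows.

The claim says that, near $m_j$, every $g$ in the fiber has eigenvalue $(z - m_j)^{-\mu_j} t(z)$, with $t(m_j)$ regular in the Levi subgroup of $\mu_j$. Its Newton point thus equals its Hodge type. By the Hodge--Newton decomposition \cite{KV}, $g$ is equal to this eigenvalue in some local trivialization.

Suppose that $g(z)$ is a regular element for every $z$ other than the $m_j$. At $\eps = 0$ the tangent complex comes from a two-term complex of sheaves on $\PP^1$. The differentials of the $b_i$ identify its cokernel with $\bigoplus_i \OO(v_i - 2)$. At the $m_j$ and at $\infty$ this is clear from the diagonal form, and elsewhere it is Steinberg's criterion for regularity. The kernel has no $H^2$, so $d\pi$ is onto.

Finally, any point of the fiber is a limit of such points. For this we vary the bundle at each zero of $\Delta_b$ within the affine Springer fiber of $g$. By the Jordan decomposition, that fiber is locally an affine Springer fiber for the Lie algebra of a centralizer, in which the regular locus is dense \cite[Proposition 3.10.1]{Ngo}.
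\end{proof}

\part{Langlands Duality} \label{partB}

\section{Quantization and the Duality Kernel} \label{kernel_section}

\subsection{Graded Quantizations}
A \emph{quantization} of an open part of $\X$ is a sheaf, in the \'etale topology, of flat, $\eps$-adically complete $\OO_S[[\eps]]$-algebras reducing to $\OO$, with Poisson bracket $\omega^{-1}$. It is \emph{graded} if it is $\Gm$-equivariant. Write $F^1$ for the complex of forms of positive degree. We'll use two standard facts.

The first is the obstruction theory of \cite[Section 4]{BK}. Suppose two graded quantizations are identified modulo $\eps^k$, compatibly with the brackets $\eps^{-1}[-,-]$. Local extensions of the identification modulo $\eps^{k+1}$ differ by vector fields, and fail to preserve the brackets by bivectors. Using $\omega$, these define a class $\xi \in H^2(F^1)$ of weight $1-k$. The algebras can be identified modulo $\eps^{k+1}$ if the image of $\xi$ in $H^1(\Omega^1)$ vanishes. Likewise, the obstruction to building the $k^{\text{th}}$ stage of a quantization lies in $H^3(F^1)$ in weight $1-k$, and it vanishes for $k=1$. The choices form a torsor under $H^2(F^1)$ in that weight.

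The second is Deligne's class \cite{Deligne}. In the analytic topology, any two quantizations $\A$, $\A'$ are locally isomorphic, and automorphisms are locally of the form $\exp(\ad f)$ with $f$ unique up to the center. This defines a \v Cech class $\delta(\A,\A') \in H^2(\OO_S[[\eps]])$, which is the difference of the periods divided by $\eps$. It is additive, and it commutes with substitutions $s \mapsto s + \eps\ell$ in the center. In the situation above it is $\eps^{k-1}$ times the de Rham class of $\xi$, plus higher order terms. If $\A'$ is Morita equivalent to $\A$ through a module lifting a line bundle $L$, then $\delta(\A,\A') = \pm c_1(L)$.

\begin{lemma} \label{quant_lemma}
Graded quantizations of $\X$ exist, and $\delta$ makes them a torsor under $H^2(X;\CC)$. Every equivariant line bundle on $\X$ lifts uniquely to an equivariant left, or right, module over each of them.
\end{lemma}

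\begin{proof}
By Lemma \ref{weight_lemma}(4), all the obstructions and choices in negative weight vanish, and the weight zero part of $H^2(F^1)$ is $H^2(X;\CC)$.
\end{proof}

\subsection{Deforming the Poincar\'e Sheaf}
For the rest of this section $\OO_\M$ denotes the $\eps$-adic completion, a commutative deformation of $\OO_\X$. In $\X \times_S \X$, the first factor will carry $\OO_\M$ and the second will carry a quantization.

\begin{prop} \label{transport_prop}
For one choice of the sign of $\omega$, there are a graded quantization $\A'$ of $\X^\dm$ and a flat equivariant deformation $K^\dm$ of $\mc P$ to an $\OO_\M \boxtimes \A'$-module, together with an isomorphism $p_{2*}(K^\dm \otimes \OO_\Op) \cong \A'$. Moreover, $\Theta^{-1}$ lifts to an $\A'$-module $\mc E'$, the section $\tau$ lifts to a map $\mc E' \to \A'$, and $a^*\tau$ lifts to a map $\Theta^{-1} \boxtimes \mc E' \to K^\dm$.
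\end{prop}

\begin{proof}
For an affine open set $V \subset \X^\dm$, let $\mc P_V = p_{1*}(\mc P|_{\X^\dm \times V})$. This quasi-coherent sheaf is the Fourier--Mukai transform of $\OO_V$. By Theorem \ref{FM_thm}, $R\Hom(\mc P_V, \mc P_{V'}) = \OO(V')$ for affine $V' \subset V$. So $\mc P_V$ has a flat deformation $K_V$ over $\OO_\M$, unique up to isomorphism, and $\A'(V) = \End(K_V)$ is a flat deformation of $\OO(V)$.

The sections of $K_V \otimes \OO_\Op$ form a free $\A'(V)$-module of rank one. Choose a generator lifting $1$. The pair of $K_V$ and this generator is unique up to \emph{unique} isomorphism. So these pairs glue, equivariantly, to give $\A'$ and $K^\dm$.

Put $\mc E' = p_{2*}(K^\dm \otimes p_1^*\Theta)$. It lifts $\Theta^{-1}$, by \eqref{theta_eq}. Restriction to $\Op$, on which $\Theta$ is trivial, lifts $\tau$. Evaluation lifts $a^*\tau$.

It remains to compute the Poisson bracket of $\A'$. Given $f \in \OO(B)$, choose a lift $\hat f \in \A'(V)$ and local lifts $f_i \in \OO_\M$. The operators $(\hat f - f_i)/\eps$ on $\mc P$ are linear over the first factor, and they lift the vector field $v' = \{f, -\}_{\A'}$ on the second. Their differences represent $\mr{KS}(\partial_\eps)f \in R^1\pi_*\OO$, up to sign. So $v'$ is vertical, and this class is the variation of $\mc P$ along $v'$, which is $\pm\iota_{v'} c_1(\Theta)$.

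By \eqref{KS_eq} the same class equals $\pm\iota_v c_1(\Theta)$, where $v$ is the Hamiltonian vector field of $f$. With the right sign for $\omega$, \eqref{R1_eq} then gives $v' = v$ for all $f$. The difference of the two brackets therefore corresponds to a $2$-form of weight one pulled back from $B^\dm$. Such a form is zero.
\end{proof}

\subsection{Extending the Quantization}
A quantization of $\X^\dm$ need not extend to $\X$. For instance, its period could have poles in $s$. We'll rule this out using the discrete isomonodromy symmetries of difference equations.

\begin{lemma} \label{period_lemma}
There is a graded quantization $\A$ of $\X$ such that $\delta(\A, \A') = 0$ over a dense open subset of $S$.
\end{lemma}

\begin{proof}
Choose a dense invariant open set $S^\circ \subset S$ over which the $m_j$ are distinct and $X_s \setminus X_s^\dm$ has codimension at least two. There $H^2(X_s^\dm;\CC) = H^2(X;\CC)$. Start with any graded quantization $\A$ of $\X$, and write $\delta(\A,\A') = \sum_k \eps^k\delta_k(s)$. The function $\delta_k$ on $S^\circ$ is homogeneous of degree $-k$.

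Modification at $\infty$ by $\nu \in \mathsf Q$ shifts $\theta$ by $\pm\eps\nu$. We can also modify $P_0$ at $m_j$ by $g$ itself, which replaces $g$ by $\sigma^*g$ there, and then modify at $\infty$ to restore the topological type. This shifts $m_j$ by $-\eps$, and shifts $\theta$ by a multiple of $\eps$. By Proposition \ref{stability_prop}(4), after shrinking $S^\circ$ these operations define automorphisms of the formal scheme $(\X^\dm|_{S^\circ}, \OO_\M)$. They cover substitutions $s \mapsto s + \eps\ell$, for a set of vectors $\ell$ spanning $S$. Modulo $\eps$ they preserve the Hitchin map and commute with the action of $H^1(\PP^1;J)$, so they are translations.

Let $u$ be one of these automorphisms. Then $u^*K^\dm$ deforms $\mc P \otimes p_2^*L$ for a line bundle $L$. By the uniqueness of $K_V$, the modules $\Hom(K_V, u^*K_V)$ define a Morita equivalence, lifting $L$, between $\A'$ and its substitution $\A'_\ell$. So $\delta(\A',\A'_\ell)$ is a constant in $H^2(X;\CC)$. So is $\delta(\A,\A_\ell)$, by Lemma \ref{quant_lemma}. By additivity,
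\[\sum_k \eps^k\big(\delta_k(s + \eps\ell) - \delta_k(s)\big)\]
is a constant. It is divisible by $\eps$, so it is zero. Hence each $\delta_k$ is constant, and $\delta_k = 0$ for $k > 0$ by homogeneity. We remove $\delta_0$ by changing $\A$.
\end{proof}

This $\A$ is the quantization in Theorem \ref{main_thm}. Let $\mc E$ be the lift of $\Theta^{-1}$ to a left $\A$-module. The bundle $\Theta$ is semiample and $\pi$-big, and $\X$ has trivial canonical bundle. So $H^1(\X;\Theta) = 0$ by Kawamata--Viehweg vanishing, and $\tau$ lifts to a homogeneous map $\mc E \to \A$.

\begin{prop} \label{extension_prop}
The restriction of $(\A, \mc E)$ to $\X^\dm$ is isomorphic to $(\A', \mc E')$.
\end{prop}

\begin{proof}
Suppose the pairs are identified modulo $\eps^k$, equivariantly and compatibly with the brackets. The two lifts of $\tau$ then agree modulo $\eps^k$, because $\tau$ has the lowest weight in $H^0(\X^\dm;\Theta)$. Let $\xi \in H^2(\X^\dm; F^1)$ be the class comparing the quantizations. Its de Rham class is $\OO(S)$-torsion, by Lemma \ref{period_lemma}.

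\emph{Step 1: $\xi$ is pulled back from $B^\dm$.} The section $e$ splits the de Rham cohomology of $\X^\dm$, compatibly with $F^1$. One summand is the cohomology of $B^\dm$. The other is that of the complex $\mc Q^\bullet$ of forms whose pullback along $e$ vanishes. We have $H^0(\mc Q^0) = 0$, and $H^1(\mc Q^0) = H^0(B^\dm;R^1\pi_*\OO)$ has positive weights. So $H^2(F^1\mc Q) \to H^2(\mc Q)$ is injective in weight $1-k$, and it suffices to show that $H^2(\mc Q)$ is torsion-free.

For this we check that $H^1(\mc Q/h) = 0$ for every irreducible $h \in \OO(S)$. This group is an extension of a submodule of $H^1(\mc Q^0/h)$ by a submodule of $H^0(\mc Q^1/h)$, so it is torsion-free over $\OO(S)/h$. Its rank is the dimension of $H^1(X_s^\dm;\CC)/H^1(B_s^\dm;\CC)$ at a general zero $s$ of $h$. This quotient embeds in the monodromy invariants in $H^1$ of a smooth fiber. By the global invariant cycle theorem these come from $H^1(X_s;\CC)$, which is zero.

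\emph{Step 2: the algebras agree modulo $\eps^{k+1}$.} By Step 1, the image of $\xi$ in $H^1(\Omega^1) \cong H^1(T)$ comes from a class $\eta \in H^1(B^\dm;\Omega^1)$. Its contraction with $c_1(\Theta)$ is the difference between the obstructions to lifting $\mc E/\eps^k$ over the two algebras. Both obstructions vanish. The image of this contraction in $H^1(B^\dm;R^1\pi_*\OO)$ corresponds to $\eta$ under \eqref{R1_eq}. So $\eta = 0$, and the identification of algebras extends. Its failure to preserve the brackets is a global $2$-form of weight $1-k$, which vanishes by Hartogs' theorem and Lemma \ref{weight_lemma}(4).

\emph{Step 3: the modules agree modulo $\eps^{k+1}$.} They differ by a class $f \in H^1(\X^\dm;\OO)$ of weight $-k$. Since $H^0(B^\dm;R^1\pi_*\OO)$ has positive weights, $f \in H^1(B^\dm;\OO)$. The obstructions to lifting $\tau$ to the two modules differ by $f\tau$, and both vanish. But $H^1(\X^\dm;\Theta) = H^1(B^\dm;\OO)\cdot\tau$, so $f = 0$.
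\end{proof}

\subsection{Extending the Kernel}
Let $\D = \OO_\M \boxtimes \A$, a deformation of the structure sheaf of $\X \times_S \X$. Write $j$ for the inclusion of the part over $B^\dm$, and define
\[K = j_*K^\dm.\]
We'll use Gabber's theorem \cite{Gabber} in the following form. The support of an $\eps$-flat coherent $\D$-module is coisotropic, so each of its components has fibers of dimension at least $d$ over its image under $p_1$. Write $N^* = \Ext^d_\D(N,\D)$.

\begin{prop} \label{kernel_prop}
The $\D$-module $K$ is coherent, equivariant and $\eps$-flat. It is supported on $\X \times_B \X$, and $K = K^{**}$.
\end{prop}

\begin{proof}
Let $V$ be a small affine chart, and let $N_V = \Gamma(V^\dm; K^\dm)$. This module is complete and $\eps$-flat, and $N_V/\eps$ embeds in $\Gamma(V; j_*\mc P)$. The latter is finitely generated, since we have removed a subset of codimension two from $\X \times_B \X$. So $N_V$ is finitely generated.

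The associated coherent sheaf maps to $K^\dm$ on $V^\dm$. This map is injective modulo $\eps$, so its cokernel is $\eps$-flat. By Propositions \ref{transport_prop} and \ref{extension_prop}, $N_V$ contains a lift of $a^*\tau$. By \eqref{theta_eq}, $a^*\tau$ is non-zero on each of the integral fibers $\{y\} \times \pi^{-1}(\pi(y))$, so it generates $\mc P$ at the generic point of that fiber. The support of the cokernel thus has fibers of dimension less than $d$, and the cokernel vanishes by Gabber's theorem. So $N_V$ is a coherent extension of $K^\dm$.

The ring $\D(V)$ is Auslander regular, so $N_V^{**}$ has no submodule supported in codimension greater than $d$. It agrees with $K^\dm$ on $V^\dm$, since $\mc P$ is Cohen--Macaulay. It therefore embeds in $\Gamma(V^\dm;K^\dm) = N_V$, and $N_V = N_V^{**}$.

For a smaller chart $V'$, the localization of $N_V$ embeds in $N_{V'}$, with cokernel of codimension at least $d+2$. The two modules then have the same dual, and hence are equal. This proves coherence.
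\end{proof}

\begin{lemma} \label{flat_lemma}
The module $K$ is flat over $\OO_\M$ at every point $(y,x)$ such that $\pi$ is smooth at $x$.
\end{lemma}

\begin{proof}
Complete at the point. By the formal Darboux theorem, $\A$ has generators $\hat q_i, \hat b_i$ with the Weyl relations, where the $\hat b_i$ lift the fiber coordinates of $B$. Lift the same coordinates to $\beta_i \in \OO_\M$. Since $K/\eps \subset j_*\mc P$, the operators $(\hat b_i - \beta_i)/\eps$ act on $K$.

The module $K$ is finite over $\widehat\OO_{\M,y}[[\hat q]]$, and these operators define a flat connection on it in the $\hat q$ directions. So $K = F[[\hat q]]$ for a finite $\widehat\OO_{\M,y}$-module $F$ of rank one, and $K^* = F^\vee[[\hat q]]$. By Proposition \ref{kernel_prop}, $F$ is reflexive, and so it is free.
\end{proof}

Let $\mc V_k$ be the right $\A$-module lifting the tensor product of the $k^{\text{th}}$ power of an ample bundle with a fixed sum of line bundles containing every character of every stabilizer. For any coherent module, tensoring with $\mc V_k$ for $k \gg 0$ kills the higher direct images, and the direct image detects whether the module is zero. Set
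\[E_k = p_{1*}(\mc V_k \otimes_\A K).\]
By Lemma \ref{weight_lemma}(3), we can view $E_k$ as an algebraic coherent sheaf on $\M$.

\begin{prop} \label{Ek_prop}
For $k \gg 0$, the sheaf $E_k$ is reflexive, and it is locally free at the generic point of every fixed locus in $\M$.
\end{prop}

\begin{proof}
The formal sheaf $E_k$ is locally free on $\X^\dm$, and $E_k = j_*j^*E_k$. So it equals its double dual.

Let $Z$ be a fixed locus, and let $N$ be the quotient of $\Tor_1^{\OO_\M}(K,\OO_Z)$ by its $\eps$-torsion. Let $y$ be a general point of $Z \cap \X$, which is non-empty since limits exist. By Lemma \ref{flat_lemma} and Proposition \ref{reduced_prop}, the support of $N$ has a fiber of dimension less than $d$ over $y$. By Gabber's theorem this fiber is empty. So for $k \gg 0$, $\Tor_1(E_k,\OO_Z)$ is $\eps$-torsion near $y$. It therefore vanishes at the generic point of $Z$, which means that $E_k$ is free there.
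\end{proof}

\section{The Langlands Equivalence} \label{equivalence_section}
Fix a very general $s$, and put $M = M_s$. By Corollary \ref{curve_cor} and Proposition \ref{Ek_prop}, we may assume the following. The stack $M$ has no complete curves. For all $k \gg 0$, the derived restriction of $E_k$ to $M$ is a reflexive sheaf, locally free at the generic points of the intersections of $M$ with the fixed loci.

Specializing $K$, in the derived sense, along $\eps \mapsto (\eps s, \eps)$ gives an equivariant kernel over $\CC[[\eps]]$ supported on $X \times_B X$. By Lemma \ref{weight_lemma}(3), $\coh(M)$ is the category of equivariant coherent modules over the specialization of $\OO_\M$, modulo $\eps$-torsion. So we obtain a functor
\[\Phi \colon D^b\coh(M) \to D^b(\Amod).\]
Write $D_0$ for the complexes on $M$ with finite support, and $D_\N$ for the complexes of $\A_s$-modules supported on $\N$. Modules supported on $\N$ have finite length, since every non-zero module has support of dimension at least $d$.

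\subsection{Adjoint Functors}
We'll use the calculus of kernels of \cite[Theorems 3.2.1 and 3.3.3]{KS}. A coherent kernel whose support is proper over both factors preserves coherence and has left and right adjoints. Their kernels are its dual, twisted by the dualizing bimodule of the target and of the source respectively. These statements apply equally to our equivariant orbifolds: the units are coevaluation maps, and that they define adjunctions is checked modulo $\eps$, where it is Grothendieck duality.

Both of our dualizing bimodules are trivial, with the same shift $[2d]$ and the same weight. On the commutative side, $\omega^d$ is a trivialization. On the other side, an invertible graded bimodule lifting $\OO_X$ is trivial, because $H^1(X;\OO)$ and $H^0(X;T)$ have no negative weights by Lemma \ref{weight_lemma}(4). So the left and right adjoints of $\Phi$ agree; call this functor $\Psi$. Applying the same statement to kernels from a point shows that $D_\N$ is a $2d$-Calabi--Yau category.

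\begin{lemma} \label{split_lemma}
There are splittings of kernels $\Psi\Phi = \id \oplus Q'$ and $\Phi\Psi = \id \oplus Q$, with $\Psi Q \cong Q'\Psi$. The support of $Q'$ in $M \times M$ dominates neither factor. The functors $\Phi$ and $\Psi$ carry $D_0$ and $D_\N$ into each other.
\end{lemma}

\begin{proof}
Work over $\CC[[\eps]]$. Compose the unit of one adjunction with the counit of the other, to obtain $\id \to \Psi\Phi \to \id$ and $\id \to \Phi\Psi \to \id$. Each composite is a central section of weight zero, so it is constant modulo $\eps$. Over the non-empty open set $X^\dm$, all four maps are isomorphisms by Theorem \ref{FM_thm}. So the composites are invertible, which gives the splittings. The triangle identity gives $\Psi Q \cong Q'\Psi$.

The kernel $Q'$ is supported on $X \times_B X$, and vanishes over $B^\dm$. By Lemma \ref{weight_lemma}(1), the support of its algebraization is proper over each factor. Its images are then closed and miss $X^\dm$, so they are proper subsets.

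The closure of a $\Gm$-orbit through $M$ meets $\eps = 0$ inside $\N$, so $\Phi(D_0) \subset D_\N$. Conversely, for $N \in D_\N$, the support of $\Psi(N)$ in $M$ is proper by Lemma \ref{weight_lemma}(1). It is finite, because $M$ has no complete curves.
\end{proof}

\subsection{Local Structure of the Category} \label{local_section}
Let $y \in M$ have stabilizer $\Gamma$, a finite subgroup of $T_\ad$. Let $(R, \mf m)$ be the completed local ring of a chart at $y$. Complexes supported at $y$ form the category $D_y$ of complexes of $R \rtimes \Gamma$-modules with finite length cohomology. Only finitely many simple modules occur in the cohomology of the objects of $\Phi(D_y)$. Let $\mathsf B_y$ be the Serre subcategory that they generate, and $D_{\mathsf B_y} \subset D_\N$ the complexes with cohomology in $\mathsf B_y$.

Let $H(N)$ be the weight zero part of $R\Gamma(\mc V_k \otimes_\A N)[\eps^{-1}]$. For $k$ large depending on $y$, this is an exact faithful functor from $\mathsf B_y$ to finite-dimensional vector spaces. If $E$ is the completion of $E_k$ at $y$, then
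\begin{equation} \label{HPhi_eq}
H\Phi(\mc F) = (E \otimes^{\mathbb L}_R \mc F)^\Gamma \qquad \text{for } \mc F \in D_y.
\end{equation}
In particular $\Phi$ is right exact on $D_y$.

An element $f$ of the product of the rings $R^\Gamma$, over all points of $M$, acts naturally on $D_0$. Define its \emph{transfer} $\tilde f$, a natural endomorphism of the identity functor of $D_\N$, as the composite
\[N \to \Phi\Psi N \xrightarrow{\Phi(f)} \Phi\Psi N \to N.\]
We normalize the two outer maps so that $\tilde 1 = 1$.

\begin{lemma} \label{transfer_lemma}
For a finite length sheaf $\mc F$, the transfer $\tilde f$ acts on $\mc H^0\Phi(\mc F)$ as $\Phi(f)$. The category $D_\N$ is the orthogonal direct sum of the $D_{\mathsf B_y}$, and $\Psi(D_{\mathsf B_y}) \subset D_y$.
\end{lemma}

\begin{proof}
The action of $f$ preserves the splitting $\Phi\Psi\Phi\mc F = \Phi\mc F \oplus \Phi Q'\mc F$. So on $\Phi\mc F$ we have $\tilde f = c \circ \Phi(f) + z_f$. Here $c$ and $z_f$ are natural in $\mc F$, the map $c$ is independent of $f$, and $z_f$ factors naturally through $\Phi Q'$.

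By Lemma \ref{split_lemma}, some non-zero $h \in R^\Gamma$ satisfies $Q'(h) = 0$ on $D_y$. Thus $z_f \circ \Phi(h) = 0$. Evaluate $z_f$ on the modules $(R/\mf m^i) \rtimes \Gamma$, apply $H \circ \mc H^0$, and pass to the limit. We obtain an $R$-linear endomorphism of $E$ killed by $h$. It is zero, as $E$ is torsion-free. By right exactness $z_f$ vanishes on every $\mc H^0\Phi(\mc F)$, and taking $f = 1$ shows that $c = 1$ there.

Each $\mc H^{-i}\Phi(\mc F)$ with $i > 0$ embeds in some $\mc H^0\Phi(\mc F')$. To see this, use the Artin--Rees lemma to find a surjection onto $\mc F$, from a finite length module, that induces zero on $\Tor_i^R(E,-)$. Then pass to its kernel and use induction on $i$.

So the transfer of the idempotent of $y$ acts by $1$ on the simple objects of $\mathsf B_y$, and by $0$ on those of $\mathsf B_{y'}$ for $y' \ne y$. These categories are therefore orthogonal. Every $N \in D_\N$ is a summand of $\Phi\Psi N$, so they exhaust $D_\N$. The last claim follows by adjunction.
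\end{proof}

\begin{prop} \label{order_prop}
Let $\Lambda = \End_R(E)^\Gamma$. The functor $H$ identifies $\mathsf B_y$ with the category of finite length $\Lambda$-modules, and $D_{\mathsf B_y}$ with its bounded derived category. The algebra $\Lambda$ is a maximal Cohen--Macaulay $R^\Gamma$-module.
\end{prop}

\begin{proof}
Pass to the ind-completions of the dg categories $D_y$ and $D_{\mathsf B_y}$, with their induced $t$-structures. The functor $N \mapsto H(N)^*$ is represented by an object $I$. It lies in degrees $\ge 0$, because $H$ is exact. By \eqref{HPhi_eq}, $\Psi I$ is the Matlis dual of $E$, which lies in degree $0$. So $\Phi\Psi I$ lies in degrees $\le 0$. Since $I$ is a summand of $\Phi\Psi I$, it lies in degree $0$.

Thus $I$ is an injective cogenerator of the ind-completion of $\mathsf B_y$, and it receives no higher extensions from $\mathsf B_y$ in the ambient category. Resolving by sums of copies of $I$ shows that $D_{\mathsf B_y} = D^b(\mathsf B_y)$. Also, $H$ identifies $\mathsf B_y$ with the finite-dimensional discrete modules over the pseudocompact algebra $\End(I)^{\mr{op}}$.

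We claim that $\Psi \colon \End(I) \to \End(\Psi I) = \Lambda^{\mr{op}}$ is an isomorphism. By adjunction,
\[\End(\Psi I) = \Hom(\Phi\Psi I, I) = \End(I) \oplus \Hom(QI, I).\]
Let $R^\Gamma$ act on the target $I$ by transfer. By Lemma \ref{transfer_lemma} this induces the usual action on $\Psi I$, so the splitting is $R^\Gamma$-linear.

Now $QI$ is a summand of $\Phi\Psi QI = \Phi Q'\Psi I$, so $\Hom(QI,I)$ is a summand of $\Hom(Q'\Psi I, \Psi I)$. The latter is a torsion $R^\Gamma$-module, by Lemma \ref{split_lemma}. But $\Lambda$ is torsion-free. So $\Hom(QI,I) = 0$, which proves the claim. It also shows that $I = \mc H^0\Phi\Psi I$, so the topology on $\Lambda$ is the $\mf m$-adic one.

The ring $R^\Gamma$ is a Gorenstein local ring of dimension $2d$, since $\Gamma$ preserves $\omega$. Iyama and Reiten prove that a faithful module-finite algebra over such a ring, whose finite length modules have a $2d$-Calabi--Yau derived category, is a symmetric order \cite[Theorem 3.2]{IR}. In particular it is maximal Cohen--Macaulay. This applies to $\Lambda$.
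\end{proof}

\begin{prop} \label{free_prop}
For every $y \in M$ and all $k \gg 0$, the module $E$ is free over $R$.
\end{prop}

\begin{proof}
Decompose $I$ into indecomposable injectives. This writes $E$ as a sum, with positive multiplicities, of modules which are indexed by the simple objects of $\mathsf B_y$ and are independent of $k$. So the germ at $y$ of the non-free locus of $E_k$ is independent of $k \gg 0$.

Suppose this germ is non-empty. Then some irreducible $Z \subset M$ is a component of the non-free locus for all $k \gg 0$. It has codimension at least $3$, since $E_k$ is reflexive. Move $y$ to a general point of $Z$, and enlarge $k$ accordingly. The preimage of $Z$ in $\spec R$ is now smooth and fixed pointwise by $\Gamma$. Let $\mf p$ be its ideal.

This preimage is not the whole fixed locus of $\Gamma$, because $E$ is free at the generic point of that locus. Linearizing the action, we find a $\Gamma$-invariant vector field $\partial$ that does not preserve $\mf p$.

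The module $E$ is a vector bundle on the punctured spectrum $V$ of $R_{\mf p}$. The obstruction to lifting $\partial$ to a derivation of this bundle is a component of its Atiyah class, and lies in
\[H^1(V;\End E)^\Gamma = H^2_{\mf p}(\Lambda_{\mf p}).\]
This group vanishes, because $\Lambda$ is Cohen--Macaulay and $\mf p$ has height at least $3$. So $\partial$ lifts, and by reflexivity the lift acts on $E_{\mf p}$. Then $\partial$ preserves the Fitting ideals of $E_{\mf p}$, and so it preserves their radicals. One of these is $\mf p$, which is a contradiction.
\end{proof}

\subsection{Conclusion of the Proof} \label{conclusion_section}
\begin{proof}[Proof of Theorem \ref{main_thm}]
The quantization is that of Lemma \ref{period_lemma}, and the kernel is that of Proposition \ref{kernel_prop}.

By Proposition \ref{free_prop}, $E$ is a projective $R \rtimes \Gamma$-module. It is a generator, because $\Phi$ kills no object by Lemma \ref{split_lemma}. So $\mc F \mapsto (E \otimes_R \mc F)^\Gamma$ is a Morita equivalence between $R \rtimes \Gamma$ and $\Lambda$. By \eqref{HPhi_eq}, Lemma \ref{transfer_lemma} and Proposition \ref{order_prop}, $\Phi$ is a $t$-exact equivalence from $D_0$ to $D_\N$. This is statement (2).

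In particular $Q'$ kills every finite length sheaf, so $Q' = 0$. The kernel $Q$ is a summand of $\Phi\Psi Q = \Phi Q'\Psi$, so $Q = 0$ too. Hence $\Phi$ is an equivalence.

It remains to prove (1). Since $\A = j_*j^*\A$, the isomorphism of Proposition \ref{transport_prop} extends to a map
\[u \colon p_{2*}(K \otimes^{\mathbb L} \OO_\Op) \to \A.\]
It is linear over $\OO(\Op)$, which acts on $\A$ through lifts of the Hitchin Hamiltonians. Apply $R\Gamma(\mc V_k \otimes_\A -)$ for $k \gg 0$. Since $\pi$ is flat, we obtain a map $u_k$ from $E_k \otimes^{\mathbb L} \OO_\Op$ to a graded free $\OO(\Op)$-module.

The map $u_k$ is an isomorphism along $B^\dm$. The support of its cone is invariant, so it has codimension at least two in $\Op$, and hence in $\Op_s$ for very general $s$.

We now know that $\Phi$ takes skyscraper sheaves to modules. Since $R\Gamma$ of a module has no negative cohomology, \eqref{HPhi_eq} shows that $E_k$ is locally free on all of $M$. So on $\Op_s$, $u_k$ is a map of vector bundles which is an isomorphism outside codimension two. It is therefore an isomorphism. This holds for all $k \gg 0$, so $u$ induces an isomorphism $\Phi(\OO_{\Op_s}) \cong \A_s$.
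\end{proof}

\end{document}
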